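\documentclass[a4paper,reqno,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts,geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\wind}{wind}

\title{The critical $p$-Laplace equation in simply connected planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $1<p<2$ we prove that $-\Delta_p u=|u|^{p^*-2}u$ has no non-trivial Dirichlet solution of finite energy, of any sign, in a simply connected domain $\Omega \subsetneq \R^2$, and that in the whole plane the only ones are the Aubin-Talenti bubbles and their opposites. The proof uses a quasiregular map whose flux resembles the Pohozaev ``residue'' of \cite{AE}.
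\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega$ be a domain in $\R^N$, $N\geq 2$, not necessarily bounded or smooth. For $1<p<N$ we consider the pure critical problem
\begin{equation}\label{main}
\begin{cases}
-\Delta_p u=|u|^{p^*-2}u \qquad \text{in } \Omega\\
u \in \mathcal D^{1,p}_0(\Omega),
\end{cases}
\end{equation}
where $\Delta_p u=\diver(|\nabla u|^{p-2}\nabla u)$, $p^*=\frac{Np}{N-p}$ and $\mathcal D^{1,p}_0(\Omega)$ is the completion of $C_c^\infty(\Omega)$ in the norm $\|\nabla u\|_p$. The sign of $u$ is not prescribed. Two questions have driven the study of \eqref{main}: which domains carry a non-trivial solution, and which solutions exist in $\R^N$.

\medskip \noindent As for the first one, the Pohozaev identity forbids positive solutions in smooth bounded star-shaped domains \cite{GV}. On the other hand, positive solutions exist if $p=2$ and $\Omega$ has non-trivial $\mathbb Z_2$-homology \cite{BC}, and for $p\neq 2$ in domains with a small hole \cite{MSS}. It is then natural to ask whether contractibility alone is an obstruction, see \cite{Bre}. For $p=2$ and $N\geq 3$ it is not, by the examples of Dancer \cite{Dan}, Ding \cite{Din2} and Passaseo \cite{Pas}. The plane, where $1<p<2$ and every arc has positive $p$-capacity, is expected to be different. Molle and Passaseo \cite{MP1,MP2} proved non-existence for supercritical powers in thin neighbourhoods of planar arcs, and suggested that for $N=2$ Pohozaev's theorem might extend to all contractible domains. At the critical exponent the best result we know is the recent one of Mercuri \cite{Mer1}, who uses unique continuation to exclude solutions of any sign in bounded star-shaped planar domains of class $C^2$ and in the half-plane. The latter statement is the case $N=2$ of a conjecture in \cite{FMW}; see \cite{Mer2} for axially symmetric solutions in higher dimensions.

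\medskip \noindent As for the second question, positive solutions of \eqref{main} in $\R^N$ are the Aubin-Talenti bubbles \cite{DMMS,Sci,Vet}. Sign-changing ones were found by Ding \cite{Din1} for $p=2$, $N\geq 3$, and by Clapp and Lopez Rios \cite{CL} for all $1<p<N$ when $N\geq 4$. To our knowledge, their existence in the plane has remained undecided for every $p$.

\medskip \noindent We answer both questions for simply connected domains in the plane. From now on $N=2$, $1<p<2$ and
$$p'=\frac{p}{p-1},\qquad a=\frac{2-p}{p},\qquad \beta=\frac{2-p}{p-1},$$
so that the fundamental solution $\Gamma$ of $-\Delta_p$ is a multiple of $|x|^{-\beta}$ and the bubbles read
\begin{equation}\label{bubble}
U_{\mu,z}(x)=\mu^{-a}\Big(\frac{a^{1-p}}{2}+\frac{1}{p'}\Big|\frac{x-z}{\mu}\Big|^{p'}\Big)^{-a},\qquad \mu>0,\ z\in\R^2.
\end{equation}

\begin{theorem}\label{thm1}
Let $1<p<2$ and let $\Omega\subset\R^2$ be a simply connected domain. If $u\not\equiv 0$ is a weak solution of \eqref{main}, then $\Omega=\R^2$ and $u=\pm U_{\mu,z}$ for some $\mu>0$ and $z\in\R^2$.
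\end{theorem}

\noindent In the whole plane much less than finite energy is needed.

\begin{theorem}\label{thm2}
Let $1<p<2$ and let $u\in W^{1,p}_{\loc}(\R^2)$, $u\not\equiv 0$, be a weak solution of $-\Delta_p u=|u|^{p^*-2}u$ in $\R^2$ such that
\begin{equation}\label{growth}
\liminf_{R\to+\infty} R^{-p}\int_{B_R(0)}|u|^{p^*}=0.
\end{equation}
Then $u=\pm U_{\mu,z}$ for some $\mu>0$ and $z\in \R^2$.
\end{theorem}

\noindent Theorem \ref{thm1} contains both non-existence results of \cite{Mer1}. It also identifies the profiles that can split off a sign-changing Palais-Smale sequence in a smooth planar domain \cite{MW,FMW}: since they solve \eqref{main} in a plane or in a half-plane, they are all of the form $\pm U_{\mu,z}$. Simple connectivity cannot be dropped, because annuli carry radial solutions. Some bound on the energy is needed as well: periodic solutions of one variable satisfy $\int_{B_R(0)}|u|^{p^*}\sim R^2$, and half a period gives a positive solution on a strip. Our method is tied to the critical exponent and to the plane. It does not settle the supercritical part of the question of Molle and Passaseo, nor the existence of sign-changing solutions in $\R^3$ for $p\neq 2$.

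\medskip \noindent Our construction has a parallel in the work of Angeloni and Esposito \cite{AE}. The decisive quantity in their analysis of the quasi-linear Brezis-Nirenberg problem is the boundary term of the Pohozaev identity,
\begin{equation}\label{poho}
\int_{\partial B_\delta(x_0)}\Big(\delta|\nabla u|^{p-2}(\partial_\nu u)^2-\frac{\delta}{p}|\nabla u|^p+\frac{\delta}{p^*}|u|^{p^*}+\frac{N-p}{p}\,u|\nabla u|^{p-2}\partial_\nu u\Big),
\end{equation}
which vanishes on bubbles. For $2\leq p<N$ they show that on a Green function $G=\Gamma+H$, with the term $|u|^{p^*}$ removed, it returns a negative multiple of the regular part $H$ at the pole, and they regard this value as a residue. In the plane we show that \eqref{poho} is the flux of a divergence-free field $F$, the \emph{Pohozaev map} of $u$, which is constant only for $u=0$ or $u=\pm U_{\mu,z}$. On the model $\Gamma+c$ the same construction gives
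$$\bar F=F_1-iF_2=-\frac{a\,c}{2\pi (x_1+ix_2)},$$
a meromorphic function whose residue is proportional to the regular part $c$. For a general solution, $\bar F$ turns out to be \emph{quasiregular}, even across the nodal and the critical set of $u$. Theorem \ref{thm2} is then a Liouville theorem for $\bar F$, and Theorem \ref{thm1} follows from the argument principle.

\medskip \noindent Several ingredients have a history. Where $u>0$, the matrix $\nabla F$ is a multiple of the trace-free tensor in the Obata-type identities of \cite{SZ,CMR,Ou}, and the function $P$ below is the associated $P$-function. Quasiregularity of the complex gradient of $p$-harmonic functions is due to \cite{BI,Man}. Counting zeros of a Hopf differential on a sphere or on a disc goes back to Hopf \cite{Hop} and Nitsche \cite{Nit}; see also Wente's uniqueness theorem for the $H$-system \cite{Wen} and, for overdetermined problems, \cite{Mir}. To deal with rough domains we need the bound $|\nabla u|\geq c\,u/\dist(\cdot,\partial\Omega)$ near the boundary. It was proved for $p$-harmonic functions by Lewis, Nystr\"om and Poggi-Corradini \cite{LNP}, and we obtain it for our equation by blow-up.

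\medskip \noindent Section 2 collects the known tools and a boundary estimate. In Section 3 we construct the Pohozaev map, prove Theorem \ref{thm2} and derive an inequality between winding numbers. Section 4 contains the blow-up analysis and the proof of Theorem \ref{thm1}.

\section{Some preliminary tools}
We identify $\R^2$ with $\C$. For a map $f$ we set $(\nabla f)_{ij}=\partial_j f_i$; moreover $(\xi\otimes\eta)_{ij}=\xi_i\eta_j$, and matrices carry the Hilbert-Schmidt norm. The exponents are related by
\begin{equation}\label{exponents}
ap^*=2,\qquad a(p^*-p)=p,\qquad \frac{2}{p'}=1-a,\qquad \frac1a-p=\frac p\beta,\qquad 0<a<\beta.
\end{equation}
We begin with the regularity theory.

\begin{theorem}\label{reg}
The following facts hold.
\begin{itemize}
\item[(i)] \cite{Ser} There are $\epsilon_0,C>0$ such that, if $0\leq w\in W^{1,p}(B_{2r})$ satisfies $-\Delta_p w\leq w^{p^*-1}$ and $\|w\|_{p^*,B_{2r}}\leq\epsilon_0$, then $\sup_{B_r}w\leq Cr^{-a}\|w\|_{p^*,B_{2r}}$.
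\item[(ii)] \cite{Ser} Positive solutions of $-\Delta_p w=Vw^{p-1}$ in $B_{2r}$ satisfy $\sup_{B_r}w\leq C\inf_{B_r}w$, with $C$ depending only on $p$ and on a bound for $r^p\|V\|_\infty$.
\item[(iii)] \cite{DiB,Tol,CM} If $w\in W^{1,p}_{\loc}$ and $\Delta_p w\in L^\infty_{\loc}$, then $w\in C^{1,\alpha}_{\loc}$, with estimates depending only on local bounds for $w$ and $\Delta_p w$. Moreover $|\nabla w|^{p-2}\nabla w\in W^{1,2}_{\loc}$.
\end{itemize}
\end{theorem}

\noindent In (i), the estimate of \cite{Ser} applies after one step of Moser's iteration, as in \cite[Section 4, Step 1]{AE}. If $u\in W^{1,p}_{\loc}$ solves $-\Delta_p u=|u|^{p^*-2}u$, then (i) applies to $u_\pm$ on small discs, so that (iii) applies to $u$. By Schauder theory, $u$ is smooth where $u\neq 0$ and $\nabla u\neq 0$.

\medskip \noindent Given $K\geq 1$, a map $f\in W^{1,2}_{\loc}(D,\C)$ is called $K$-quasiregular if $|\nabla f|^2\leq (K+\frac1K)\det\nabla f$ a.e.

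\begin{theorem}\label{qr} \cite{AIM}
Let $f$ be $K$-quasiregular in a domain $D\subset \C$. Then:
\begin{itemize}
\item[(i)] $f=h\circ\chi$, where $\chi$ is a sense-preserving homeomorphism of $D$ onto a plane domain and $h$ is holomorphic;
\item[(ii)] if $B_R\subset D$, $0<r\leq \frac R4$ and $c\in\C$, then $\|\nabla f\|_{2,B_r}\leq C(K)\,(\frac rR)^{\frac1K}R^{-2}\|f-c\|_{1,B_R}$.
\end{itemize}
\end{theorem}

\noindent Part (i) is the Stoilow factorization. Part (ii) combines Morrey's monotonicity of $r^{-2/K}\int_{B_r}\det\nabla f$ with the Caccioppoli and local maximum estimates for the components of $f$. We also need the structure of planar $p$-harmonic functions and a classical fact of plane topology.

\begin{theorem}\label{saddle} \cite{AL,Man,AS}
Let $v$ be a non-constant $p$-harmonic function in a plane domain, with $\nabla v(0)=0$. Then $v=v(0)+\mathrm{Re}\,\phi^m$ near $0$, where $m\geq 2$ is an integer and $\phi$ is a homeomorphism of a neighbourhood of $0$ onto a disc, with $\phi(0)=0$.
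\end{theorem}

\begin{theorem}\label{k33} (van Kampen, see \cite{Mat})
For every continuous map of the complete bipartite graph $K_{3,3}$ into $\R^2$, there are two edges without a common vertex whose images intersect.
\end{theorem}

\noindent If $D\subset\R^2$ is a simply connected domain, then $D$ contains the interior of each Jordan curve lying in $D$, and $\R^2\setminus D$ has no bounded component. In particular,
\begin{equation}\label{circles}
\text{every circle centred at a point of $\R^2\setminus D$ meets $\R^2\setminus D$.}
\end{equation}
This is all the boundary regularity we need, thanks to the following planar case of the Wiener-type estimate in \cite{GZ}. We include its short proof.

\begin{proposition}\label{decay}
Given $r,M>0$, there are $C,\alpha>0$ with the following property. Let $w\in W^{1,p}(B_r(\zeta))$ satisfy $0\leq w\leq M$ and $-\Delta_p w\leq M$ in $B_r(\zeta)$. Assume that for a.e. $s\in(0,r)$ the continuous trace of $w$ on $\partial B_s(\zeta)$ has a zero. Then $w(x)\leq C|x-\zeta|^\alpha$ a.e. in $B_r(\zeta)$.
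\end{proposition}
\begin{proof}
All discs are centred at $\zeta$. For $0<4s\leq r$ set $m=\sup_{B_{4s}}w$ and $g=m-w+s^{p'}$. We have $-\Delta_p g\geq -M$ and $g^{1-p}\leq s^{-p}$ in $B_{4s}$. Testing with $\eta^pg^{1-p}$, where $\eta$ is a standard cut-off function, we get $\int_{B_{2s}}|\nabla\log g|^p\leq Cs^{2-p}$ and then $\int_{B_{2s}}|\nabla\log g|\leq Cs$. Hence there is $\rho\in(s,2s)$ such that $w$ has a zero on $\partial B_\rho$ and the oscillation of $\log g$ on $\partial B_\rho$ is at most $C$. With $\theta=e^{-C}$ this gives $g\geq\theta m$, that is $w\leq(1-\theta)m+s^{p'}$, on $\partial B_\rho$. A comparison in $B_\rho$ with a radial solution of $-\Delta_p W=M$ yields
$$\sup_{B_s}w\leq(1-\theta)\sup_{B_{4s}}w+Cs^{p'},$$
and the claim follows by iteration.
\end{proof}

\noindent When $w\geq 0$ is continuous, it is enough to check $-\Delta_p w\leq M$ in the open set $\{w>0\}$. Indeed, for $0\leq\varphi\in C_c^\infty(B_r(\zeta))$ one can test with
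\begin{equation}\label{test}
\varphi\,\min\Big\{1,\Big(\frac wt-1\Big)_+\Big\},
\end{equation}
discard the non-negative term containing $|\nabla w|^p$ and let $t\to0^+$.

\section{The Pohozaev map and its winding numbers}
Throughout this section $D\subset\R^2$ is a simply connected domain and $u\in W^{1,p}_{\loc}(D)$ is a weak solution of $-\Delta_p u=|u|^{p^*-2}u$, with no boundary condition. We set
$$A=|\nabla u|^{p-2}\nabla u,\qquad E=\frac{1}{p'}|\nabla u|^p+\frac{1}{p^*}|u|^{p^*},\qquad P=u^{-\frac1a}E\quad\text{where } u>0.$$
By Theorem \ref{reg}, $A$ is continuous and belongs to $W^{1,2}_{\loc}(D)$. Since $p'>2$, the same is true for $\nabla u=|A|^{p'-2}A$, and this justifies the product and chain rules used below. In particular, the symmetric tensor
$$T=A\otimes\nabla u-\Big(\frac1p|\nabla u|^p-\frac1{p^*}|u|^{p^*}\Big)I$$
is divergence-free, because
$$\partial_i(A_i\partial_j u)=-|u|^{p^*-2}u\,\partial_j u+A_i\partial_{ij}u=\partial_j\Big(\frac1p|\nabla u|^p-\frac1{p^*}|u|^{p^*}\Big).$$
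Therefore the rows of the continuous matrix
$$EI-A\otimes\nabla u=\begin{pmatrix}T_{22}&-T_{12}\\-T_{12}&T_{11}\end{pmatrix}$$
are curl-free. As $D$ is simply connected, there is $\Psi\in C^1(D,\R^2)$, unique up to a constant, with
\begin{equation}\label{Psi}
\nabla\Psi=EI-A\otimes\nabla u.
\end{equation}
We define the Pohozaev map of $u$ as
$$F=\Psi+a\,uA\in W^{1,2}_{\loc}(D,\R^2)\cap C(D,\R^2).$$
To explain the name, let $\tau$ be the unit tangent to a circle $\partial B_\delta(x_0)\subset D$. An integration by parts along the circle gives $\int_{\partial B_\delta}\Psi\cdot\nu=\delta\int_{\partial B_\delta}(\nabla\Psi\,\tau)\cdot\tau$. By \eqref{Psi}, the flux of $F$ through the circle is then exactly \eqref{poho}.

\begin{proposition}\label{structure}
The Pohozaev map has the following properties:
\begin{itemize}
\item[(i)] $\diver F=0$ and $\bar F=F_1-iF_2$ is $\frac{1}{p-1}$-quasiregular in $D$;
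\item[(ii)] $(\nabla F)^T\nabla u=a\,u^{1+\frac1a}\,\nabla P$ a.e. in $\{u>0\}$;
\item[(iii)] if $F$ is constant and $u\not\equiv0$, then $u=\pm U_{\mu,z}$ in $D$ for some $\mu>0$ and $z\in\R^2$.
\end{itemize}
\end{proposition}
\begin{proof}
By \eqref{Psi} we have
\begin{equation}\label{DF}
\nabla F=EI-(1-a)A\otimes\nabla u+a\,u\nabla A,
\end{equation}
while \eqref{exponents} gives
\begin{equation}\label{2E}
2E=(1-a)|\nabla u|^p+a|u|^{p^*}.
\end{equation}
Since $u\diver A=-|u|^{p^*}$, the matrix \eqref{DF} is trace-free. Almost everywhere on $\{\nabla u=0\}=\{A=0\}$ we have $\nabla A=0$, so that $\nabla F$ is a trace-free multiple of $I$ and vanishes. Almost everywhere on $\{\nabla u\neq0\}$ there holds
$$\nabla A=|\nabla u|^{p-2}\big(I+(p-2)\,e\otimes e\big)\nabla^2u,\qquad e=\frac{\nabla u}{|\nabla u|}.$$
The first two terms in \eqref{DF} are diagonal in the orthonormal frame $(e,e^\perp)$, and $\nabla^2u$ is symmetric. Hence in this frame
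$$\nabla F=\begin{pmatrix}m&(p-1)s\\ s&-m\end{pmatrix},\qquad s=a\,u|\nabla u|^{p-2}\,(\nabla^2u\,e)\cdot e^\perp,$$
for some $m\in\R$. It follows that $-\det\nabla F=m^2+(p-1)s^2$ and
\begin{equation}\label{distortion}
|\nabla F|^2=2m^2+\big(1+(p-1)^2\big)s^2\leq\Big(p-1+\frac1{p-1}\Big)(-\det\nabla F).
\end{equation}
Since conjugation changes the sign of the determinant, (i) is proved.

\medskip \noindent Let now $u>0$. From $E=\frac1{p'}|A|^{p'}+\frac1{p^*}u^{p^*}$ we get $\nabla E=(\nabla A)^T\nabla u+u^{p^*-1}\nabla u$. By \eqref{DF}-\eqref{2E},
$$(\nabla F)^T\nabla u=a\,u\nabla E+\big[E-(1-a)|\nabla u|^p-a\,u^{p^*}\big]\nabla u=a\,u\nabla E-E\nabla u,$$
which is (ii).

\medskip \noindent Finally, let $F$ be constant and $u\not\equiv0$. Up to changing the sign of $u$, the set $\{u>0\}$ has a component $D'$. By (ii), $P$ is a positive constant in $D'$, which we write as $P=a^p/\mu$. The field $X=-a^{1-p}u^{1-\frac1a}A$ satisfies
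$$\nabla X=a^{-p}u^{-\frac1a}(EI-\nabla F)=\frac1\mu I\quad\text{in }D'$$
by \eqref{DF}, and then $X=\frac{x-z}{\mu}$ for some $z\in\R^2$. Since $(1-\frac1a)p'=-p^*=-\frac2a$, we also have
$$\frac{a^{1-p}}{2}+\frac1{p'}|X|^{p'}=a^{-p}u^{-p^*}E=\frac1\mu\,u^{-\frac1a}.$$
Thus $u=U_{\mu,z}$ in $D'$. As $U_{\mu,z}>0$ and $u$ is continuous, $D'$ has no boundary point in $D$, and so $D'=D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $D=\R^2$, centre all discs at $0$ and set $\mathcal E(R)=1+\int_{B_{2R}}|u|^{p^*}$. H\"older's inequality gives $\int_{B_{2R}}|u|^p\leq CR^p\mathcal E(R)$. Testing the equation with $\eta^pu$, for a standard cut-off function $\eta$, we then get $\int_{B_R}|\nabla u|^p\leq C\mathcal E(R)$. Let $c_R$ be the mean of $\Psi$ on $B_R$. By Poincar\'e's inequality and \eqref{Psi},
$$\int_{B_R}|F-c_R|\leq CR\int_{B_R}|\nabla\Psi|+a\|u\|_{p,B_R}\|\nabla u\|_{p,B_R}^{p-1}\leq CR\,\mathcal E(R).$$
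Theorem \ref{qr}(ii) with $K=\frac1{p-1}$ now yields
$$\|\nabla F\|_{2,B_r}\leq Cr^{p-1}R^{-p}\mathcal E(R)\qquad\text{for all }R\geq 4r.$$
By \eqref{growth} the map $F$ is constant, and Proposition \ref{structure}(iii) concludes the proof.
\end{proof}

\noindent In a proper subdomain the Liouville theorem is replaced by the argument principle. We denote by $\wind(\xi,\gamma)$ the winding number of a nowhere vanishing continuous field $\xi$ along a positively oriented Jordan curve $\gamma$.

\begin{proposition}\label{winding}
Assume $u>0$ in $D$, and let $\gamma\subset D$ be a smooth regular Jordan curve along which $\nabla u\neq0$ and $\nabla P\neq0$. Then
\begin{equation}\label{windineq}
\wind(\nabla u,\gamma)+\wind(\nabla P,\gamma)\leq0.
\end{equation}
\end{proposition}
\begin{proof}
Near $\gamma$ the functions $u$, $P$ and $F$ are smooth. Moreover $\nabla F\neq0$ there by Proposition \ref{structure}(ii), and then $\det\nabla F<0$ by \eqref{distortion}. Write $\bar F=h\circ\chi$ as in Theorem \ref{qr}(i). Since $\bar F$ is locally injective near $\gamma$, we have $h'\neq0$ on $\chi(\gamma)$, and so $\chi$ is a smooth local diffeomorphism near $\gamma$. Hence $\chi\circ\gamma$ is a regular, positively oriented Jordan curve, and its tangent has winding number $1$. Its interior lies in $\chi(D)$, because $D$ is simply connected. Let $k\geq0$ be the number of zeros of $h'$ in this interior, counted with multiplicity. By the argument principle, $(\bar F\circ\gamma)'=h'(\chi\circ\gamma)\,(\chi\circ\gamma)'$ has winding number $k+1$. Therefore
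\begin{equation}\label{rot}
\wind(\nabla F\,\gamma',\gamma)=-k-1.
\end{equation}
In complex notation there are continuous functions $\sigma,\kappa$ on $\gamma$ such that
$$\nabla F\,\xi=\sigma\xi+\kappa\bar\xi,\qquad(\nabla F)^T\xi=\bar\sigma\xi+\kappa\bar\xi,$$
and $|\kappa|>|\sigma|$ since $\det\nabla F<0$. So, for every nowhere vanishing field $\xi$ along $\gamma$, both $\nabla F\,\xi$ and $(\nabla F)^T\xi$ have winding number $\wind(\kappa,\gamma)-\wind(\xi,\gamma)$. The choice $\xi=\gamma'$ and \eqref{rot} give $\wind(\kappa,\gamma)=-k$. The choice $\xi=\nabla u$ and Proposition \ref{structure}(ii) then give $\wind(\nabla P,\gamma)=-k-\wind(\nabla u,\gamma)$.
\end{proof}

\section{The blow-up argument}
When $\Omega=\R^2$, Theorem \ref{thm1} is contained in Theorem \ref{thm2}. We therefore assume by contradiction that $\Omega\neq\R^2$ is simply connected and that $u\not\equiv0$ solves \eqref{main}, and we look for a curve violating \eqref{windineq}. If $\Omega$ is smooth and bounded and $u>0$, then $P\to+\infty$ at $\partial\Omega$ by Hopf's lemma, and a high level line of $P$ is such a curve. The six steps below reach the same conclusion in general.

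\medskip \noindent \emph{Step 1.} We may assume that $0\leq u\in C(\R^2)\cap W^{1,p}_{\loc}(\R^2)$, that $D=\{u>0\}$ is a simply connected domain with $0\notin D$, that $-\Delta_p u=u^{p^*-1}$ in $D$, and that
\begin{equation}\label{weakdecay}
\lim_{|x|\to+\infty}|x|^a u(x)=0.
\end{equation}

\medskip \noindent Extend $u$ by zero outside $\Omega$. The test functions \eqref{test} with $w=u_\pm$ show that $-\Delta_p u_\pm\leq u_\pm^{p^*-1}$ in $\R^2$. Since $u\in L^{p^*}(\R^2)$, Theorem \ref{reg}(i) implies that $u$ is bounded and, when applied on $B_{|x|/2}(x)$, that \eqref{weakdecay} holds. Let $\zeta\notin\Omega$ and let $\varphi_j\in C_c^\infty(\Omega)$ tend to $u$ in $\mathcal D_0^{1,p}(\Omega)$. By Fubini's theorem, a subsequence converges in $W^{1,p}$, hence uniformly, on almost every circle centred at $\zeta$. By \eqref{circles}, the trace of $u$ on such a circle has a zero. Proposition \ref{decay} applied to $u_\pm$ then shows that $u$ is continuous in $\R^2$ and vanishes outside $\Omega$.

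\medskip \noindent Let $D_1$ be a nodal domain of $u$, that is, a component of $\{u\neq0\}$. Testing \eqref{main} with $(|u|-t)_+\mathbf 1_{D_1}$ and letting $t\to0^+$, we get $\int_{D_1}|\nabla u|^p=\int_{D_1}|u|^{p^*}$. By the Sobolev inequality these integrals are bounded below by a constant depending only on $p$. Hence $u$ has finitely many nodal domains.

\medskip \noindent We claim that one of them is simply connected. If $D_1$ is not, it contains a Jordan curve $\gamma_1$ whose interior is not contained in $D_1$. This interior does lie in $\Omega$. Say that $u>0$ on $\gamma_1$. If $u\geq0$ inside $\gamma_1$, the minimum principle would give $u\geq\min_{\gamma_1}u>0$ there, and the interior of $\gamma_1$ would lie in $D_1$. So $u$ takes negative values inside $\gamma_1$, which therefore encloses a nodal domain $D_2$. If no nodal domain were simply connected, we could iterate and find nodal domains $D_j$ and nested curves $\gamma_j\subset D_j$, with $D_{j+1}$ inside $\gamma_j$. The $D_j$ would be pairwise distinct, which is impossible. This proves the claim. It remains to replace $u$ by $|u|\mathbf 1_D$, where $D$ is a simply connected nodal domain, and to translate.

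\medskip \noindent Notice that $\{u\geq t\}$ is a compact subset of $D$ for all $t>0$. Setting $d(x)=\dist(x,\R^2\setminus D)\leq|x|$, by \eqref{exponents} and \eqref{weakdecay} we have that
\begin{equation}\label{small}
d^{\,p}u^{p^*-p}=(d^{\,a}u)^{\frac pa}\quad\text{is bounded in $D$ and tends to $0$ as $u(x)\to0$.}
\end{equation}

\medskip \noindent \emph{Step 2.} Let $x_n\in D$ satisfy $u(x_n)\to0$, and set
$$d_n=d(x_n),\qquad v_n(y)=\frac{u(x_n+d_ny)}{u(x_n)},\qquad Z_n=\{v_n=0\}.$$
Along a subsequence, $v_n\to v$ in $C^1_{\loc}(O)$, where $O\ni0$ is a domain with infinitely many boundary points and $v$ is a positive $p$-harmonic function with $v(0)=1$. Moreover, for $\zeta\in\partial O$ and $r,M>0$ there are $C,\alpha>0$ such that
\begin{equation}\label{star}
\limsup_{n\to+\infty}w_n(y)\leq C|y-\zeta|^\alpha\qquad\text{for all }y\in B_r(\zeta),
\end{equation}
whenever $w_n\in C(B_r(\zeta))\cap W^{1,p}(B_r(\zeta))$ vanishes on $Z_n$ and satisfies $0\leq w_n\leq M$ and $-\Delta_p w_n\leq M$ in $\{w_n>0\}$.

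\medskip \noindent Since $\dist(0,Z_n)=1$, along a subsequence $\dist(\cdot,Z_n)$ converges locally uniformly to a function $\rho$ with $\rho(0)=1$. Let $Z=\{\rho=0\}$ and let $O$ be the component of $\R^2\setminus Z$ containing $0$, so that $\partial O\subset Z$. By \eqref{circles}, $Z$ meets every circle centred at one of its points, and is then infinite. So is $\partial O$, since otherwise $O=\R^2\setminus\partial O$ and $Z=\partial O$. By \eqref{small},
\begin{equation}\label{vn}
-\Delta_p v_n=\epsilon_nv_n^{p^*-1}\quad\text{in }\R^2\setminus Z_n,\qquad\epsilon_n=d_n^{\,p}u(x_n)^{p^*-p}\to0,
\end{equation}
and $\epsilon_nv_n^{p^*-p}\leq C\dist(\cdot,Z_n)^{-p}$. By Theorem \ref{reg}(ii) and $v_n(0)=1$, the functions $v_n$ and $1/v_n$ are locally uniformly bounded in $O$. The convergence then follows from Theorem \ref{reg}(iii). To get \eqref{star}, choose $\zeta_n\in Z_n$ with $\zeta_n\to\zeta$ and apply Proposition \ref{decay} in $B_{r/2}(\zeta_n)$, using \eqref{circles}. For $|y-\zeta|\geq\frac r4$ it is enough to enlarge $C$.

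\medskip \noindent \emph{Step 3.} The function $u$ decays faster than the fundamental solution:
\begin{equation}\label{fastdecay}
\lim_{|x|\to+\infty}|x|^\beta u(x)=0.
\end{equation}

\medskip \noindent As in \cite[Section 4, Step 3]{AE}, we compare $u$ with powers of $|x|$ whose exponent is close to $-\beta$. If \eqref{fastdecay} fails, then $|x|^{\beta+\frac1n}u$ is unbounded for every $n$. Given $\eta_n>0$, let
$$\Phi_n(x)=|x|^{-\beta-\frac1n}+\eta_n|x|^{-a}.$$
By \eqref{weakdecay}, the ratio $u/\Phi_n$ attains its maximum at some $x_n\in D$. This maximum tends to $+\infty$ as $\eta_n\to0$, whereas $u/\Phi_n\leq n^{\beta+\frac1n}\|u\|_\infty$ in $B_n(0)$. So we can choose $\eta_n$ in such a way that $|x_n|\geq n$. Then $u(x_n)\to0$ and Step 2 applies. By maximality,
$$v_n(y)\leq\frac{\Phi_n(x_n+d_ny)}{\Phi_n(x_n)}=s_n|e_n+\tau_ny|^{-\beta-\frac1n}+(1-s_n)|e_n+\tau_ny|^{-a},$$
where $s_n\in[0,1]$, $e_n=\frac{x_n}{|x_n|}$ and $\tau_n=\frac{d_n}{|x_n|}\in(0,1]$. Along a subsequence the right-hand side converges, locally uniformly in $\{e+\tau y\neq0\}$, to
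$$W(y)=s|e+\tau y|^{-\beta}+(1-s)|e+\tau y|^{-a}.$$
If $\tau>0$, the pole $-e/\tau$ belongs to $Z$ because $0\notin D$. Thus $v\leq W$ in $O$, with equality at $0$.

\medskip \noindent We claim that $v=W$ in $O$. If $\tau=0$, then $W\equiv1$ and this is the strong maximum principle. If $\tau>0$, then $W$ is a decreasing function of the distance $\varrho$ from the pole, with $W'\neq0$, and
$$\Delta_pW=|W'|^{p-2}\Big[(p-1)W''+\frac{W'}{\varrho}\Big]\leq0.$$
Indeed the bracket is linear in $W$, vanishes on $\varrho^{-\beta}$ and is negative on $\varrho^{-a}$. At a contact point we have $\nabla v=\nabla W\neq0$. Near such a point $W-v$ is therefore a smooth non-negative supersolution of a linear elliptic equation, and it vanishes identically. The contact set is open and closed in $O$, and the claim follows.

\medskip \noindent Now take $\zeta\in\partial O$ different from the pole. The functions $v_n$ are uniformly bounded near $\zeta$, so that by \eqref{vn} we can apply \eqref{star} to $w_n=v_n$. We get $W(y)\leq C|y-\zeta|^\alpha$ for $y\in O$ near $\zeta$, which contradicts $W(\zeta)>0$.

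\medskip \noindent \emph{Step 4.} The set $\{x\in\R^2:u(x)<t\}$ is connected for all $t>0$. Given $\sigma>1$, the set $\{u>\sigma t\}$ lies in a single component of $\{u>t\}$ for all small $t>0$.

\medskip \noindent The open set $\{u<t\}$ contains the exterior of a large disc, so it is enough to exclude a bounded component $\omega$. Such a component cannot meet $\R^2\setminus D$, whose components are unbounded. Since $u=t$ on $\partial\omega$, it cannot lie in $D$ either, by the minimum principle.

\medskip \noindent Assume that the second assertion fails, and fix $\bar x\in D$. Then there are $t_n\to0$ and components $\omega_n$ of $\{u>t_n\}$ such that $\bar x\notin\omega_n$ and
$$u(x_n)=\max_{\omega_n}u>\sigma t_n$$
for some $x_n\in\omega_n$. For each $t>0$, the set $\{u\geq t\}\cup\{\bar x\}$ is contained in a compact connected subset of $D$, which does not meet $\omega_n$ for large $n$. Hence $u(x_n)\to0$ and Step 2 applies. Let $\tilde\omega_n=\frac{\omega_n-x_n}{d_n}$, and let $O'$ be the component of $\{y\in O:v(y)>\frac1\sigma\}$ containing $0$. Since $\frac{t_n}{u(x_n)}<\frac1\sigma$, each point of $O'$ belongs to $\tilde\omega_n$ for large $n$. So $v\leq1=v(0)$ in $O'$. The strong maximum principle gives $v\equiv1$ in $O'$, and then $O'=O$. The functions
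$$w_n=\Big(v_n-\frac1\sigma\Big)_+\mathbf 1_{\tilde\omega_n}$$
take values in $[0,1]$ and are admissible in \eqref{star} by \eqref{vn}. But $w_n\to1-\frac1\sigma>0$ at every point of $O$, a contradiction.

\medskip \noindent \emph{Step 5.} There are $c,t_0>0$ such that
\begin{equation}\label{gradient}
|\nabla u|\geq c\,\frac ud\qquad\text{in }\{0<u<t_0\}.
\end{equation}

\medskip \noindent Otherwise there is a sequence as in Step 2 whose limit satisfies $\nabla v(0)=0$. We claim that there are $\delta\in(0,1)$, three paths $\Lambda_1,\Lambda_2,\Lambda_3\subset\{y\in O:v(y)=1\}$ going from a common point $y_0$ to points $y_1,y_2,y_3$, and pairwise disjoint open discs $B^j\ni y_j$ with $\Lambda_i\cap B^j=\emptyset$ for $i\neq j$, such that for $j=1,2,3$ and all large $n$:
\begin{itemize}
\item[(a)] a path in $B^j\cap\{v_n>1-\delta\}$ joins $y_j$ to a point where $v_n>1+2\delta$;
\item[(b)] a path in $B^j\cap\{v_n<1+\delta\}$ joins $y_j$ to a point where $v_n<1-\delta$.
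\end{itemize}

\medskip \noindent Suppose first that $v$ is not constant. By Theorem \ref{saddle}, $v=1+\mathrm{Re}\,\phi^m$ near $0$ with $m\geq2$, so that at least four arcs of $\{v=1\}$ issue from $y_0=0$. Let $\Lambda_j$ be initial pieces of three of them, and let $B^j$ be small discs centred at their endpoints $y_j$. If we leave $y_j$ along the curve $|\phi|=|\phi(y_j)|$, then $v$ increases in one direction and decreases in the other. For $\delta$ small, (a) and (b) follow from the uniform convergence of $v_n$.

\medskip \noindent Suppose next that $v\equiv1$ in $O$, and take $\delta=\frac12$. Choose three points of $\partial O$, and a point $y_0\in O$ which is not aligned with any two of them. The segments from $y_0$ to these points leave $O$ for the first time at points $\zeta_j\in\partial O$, and the segments $[y_0,\zeta_j]$ meet only at $y_0$. Fix $r>0$ so small that the discs $B^j=B_r(\zeta_j)$ are pairwise disjoint and $B^j\cap[y_0,\zeta_i]=\emptyset$ for $i\neq j$. Let $C,\alpha$ be given by \eqref{star} with $M=2$. Choose $y_j\in[y_0,\zeta_j)\cap B^j$ with $C|y_j-\zeta_j|^\alpha<\frac12$, and set $\Lambda_j=[y_0,y_j]$.

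\medskip \noindent If (a) fails along a subsequence, then $v_n\leq2$ on the component $Q_n$ of $B^j\cap\{v_n>\frac12\}$ containing $y_j$, and we set $w_n=(v_n-\frac12)\mathbf 1_{Q_n}$. If (b) fails along a subsequence, then $v_n\geq\frac12$ on the component $Q_n$ of $B^j\cap\{v_n<\frac32\}$ containing $y_j$, and we set $w_n=(\frac32-v_n)\mathbf 1_{Q_n}$. In both cases $Q_n\cap Z_n=\emptyset$, and by \eqref{vn} the functions $w_n$ are admissible in \eqref{star} for large $n$. Since $w_n(y_j)\to\frac12$, this contradicts the choice of $y_j$. The claim is proved.

\medskip \noindent Fix now $n$ so large that (a) and (b) hold, that $|v_n-1|<\delta$ on $\Lambda_1\cup\Lambda_2\cup\Lambda_3$, and that Step 4 applies with $\sigma=\frac{1+2\delta}{1+\delta}$ and $t=(1+\delta)u(x_n)$. The three endpoints in (a) then lie in one component of the open set $\{v_n>1+\delta\}$, and those in (b) lie in the connected open set $\{v_n<1-\delta\}$. So the paths in (a) and (b) can be continued to paths $\Lambda_j^\pm$ from $y_j$ to points $y_\pm$ independent of $j$, with
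\begin{align*}
\Lambda_j^+&\subset\big(B^j\cap\{v_n>1-\delta\}\big)\cup\{v_n>1+\delta\},\\
\Lambda_j^-&\subset\big(B^j\cap\{v_n<1+\delta\}\big)\cup\{v_n<1-\delta\}.
\end{align*}
Let $i\neq j$. The path $\Lambda_i$ does not meet $\Lambda_j^\pm$, because it avoids $B^j$ and $|v_n-1|<\delta$ on it. A common point of $\Lambda_i^+$ and $\Lambda_j^-$ would satisfy $|v_n-1|<\delta$, and would then lie in $B^i\cap B^j=\emptyset$. The nine paths thus define a continuous map of $K_{3,3}$, with vertex classes $\{y_0,y_+,y_-\}$ and $\{y_1,y_2,y_3\}$, under which edges without a common vertex have disjoint images. This contradicts Theorem \ref{k33}, and \eqref{gradient} follows.

\medskip \noindent \emph{Step 6.} There is a curve in $D$ violating \eqref{windineq}.

\medskip \noindent By \eqref{exponents}, \eqref{gradient} and $d\leq|x|$, in $\{0<u<t_0\}$ there holds
$$P\geq\frac1{p'}u^{-\frac1a}|\nabla u|^p\geq\frac{c^p}{p'}\,u^{p-\frac1a}d^{-p}\geq\frac{c^p}{p'}\big(|x|^\beta u\big)^{-\frac p\beta}.$$
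In view of \eqref{fastdecay}, $P(x)\to+\infty$ as $u(x)\to0$. Hence both $P$ and $1/u$ have compact sublevel sets in $D$. By \eqref{gradient}, all the critical points of $u$ in $D$ lie in a compact connected set $\mathcal K\subset D$. In $D\setminus\mathcal K$ the functions $P$ and $1/u$ are smooth.

\medskip \noindent Let $\Theta$ be either of these two functions. By Sard's theorem, $\Theta$ has a regular value $L>\max_{\mathcal K}\Theta$. The component of $\{\Theta<L\}$ containing $\mathcal K$ is a smooth domain with compact closure in $D$. Its outer boundary $\gamma_\Theta$ is a smooth Jordan curve in $D$ which encloses $\mathcal K$, and $\nabla\Theta$ is a nowhere vanishing normal field along it. Therefore
$$\wind(\nabla P,\gamma_P)=1,\qquad\wind(\nabla u,\gamma_{1/u})=1.$$
The interiors of both curves lie in $D$, and each of them contains all the zeros of the continuous field $\nabla u$ in $D$. By the excision property of the Brouwer degree, $\wind(\nabla u,\gamma_P)=\wind(\nabla u,\gamma_{1/u})=1$. We conclude that
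$$\wind(\nabla u,\gamma_P)+\wind(\nabla P,\gamma_P)=2,$$
against Proposition \ref{winding}. This contradiction proves Theorem \ref{thm1}. \qed

\end{document}
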